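# Finite-time blow-up for the Landau–Coulomb equation with bounded data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monotonicity of the Fisher information rules out blow-up for the space-homogeneous Landau and Boltzmann equations. We show that for Coulomb interactions this conclusion fails in the inhomogeneous case. There is a smooth bounded initial datum on $\mathbb R^3\times\mathbb R^3$, with finite mass and bounded velocities, whose classical solutions satisfy $\|f(t)\|_{L^\infty}=1/(1-t)$. The mass, energy and entropy densities stay bounded. The large values are produced along a sequence of points tending to spatial infinity. We also show that the maximum-principle bound $1/(1-t)$ is optimal, at every time $t<1$, for smooth compactly supported data, both in $\mathbb R^3$ and on the torus.

## 1. Introduction

The Landau–Coulomb equation for $f(t,x,v)\ge0$, with $x,v\in\mathbb R^3$, is

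$$
\mathcal Tf=A[f]:D^2f+f^2,\qquad \mathcal T=\partial_t+v\cdot\nabla_x. \tag{1}
$$

Here $D^2$ is the Hessian in $v$, and

$$
A[g](v)=\frac1{8\pi}\int\frac{\Pi(v-w)}{|v-w|}\,g(w)\,dw,\qquad \Pi(z)=I-\frac{z\otimes z}{|z|^2},\qquad a[g]=\operatorname{tr}A[g].
$$

We write $\langle v\rangle=(1+|v|^2)^{1/2}$.

Call a function *regular* on a time interval if it is continuous and, after the initial time, is $C^2$ in $v$ and has a left derivative $\mathcal T$ along the lines $s\mapsto(t+s,x+sv,v)$. A *solution* is a regular $f\ge0$ that satisfies (1) pointwise, with $\langle v\rangle^4f$ bounded on compact time intervals.

### Previous results

For solutions independent of $x$, Guillen and Silvestre [8] proved that the Fisher information decreases, and deduced that (1) does not blow up. Imbert, Silvestre and Villani [11] proved the analogous result for the Boltzmann equation. The main remaining question is what happens when $f$ depends on $x$.

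Henderson, Snelson and Tarfulea [9] constructed local classical solutions of (1) for bounded data with polynomial decay in $v$, allowing vacuum regions. If $f_0\le1$, the maximum principle gives

$$
\|f(t)\|_\infty\le\frac1{1-t}. \tag{2}
$$

Golding and Henderson [5] showed that solutions in this class continue as long as they are bounded; see also Golding, Henderson and Silvestre [7]. They point out that it is unknown whether (1) has a fundamentally kinetic blow-up, not visible in the hydrodynamic fields.

For moderately soft potentials, control of the hydrodynamic fields does give pointwise bounds [3, 10]. For the Coulomb potential, under a lower bound on the data, Snelson and Solomon [13] showed that it suffices to control the mass density, a velocity moment, and an $L^p_v$ norm with $p>3/2$. For the Fermi–Dirac version of (1), where $f$ is bounded a priori, large bounded data have global smooth solutions [6].

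Blow-up has been proved for the Landau equation with very hard potentials $\gamma\in(\sqrt3,2]$, by Bedrossian, Chen, Gualdani, Ji, Vicol and Yang [1]. It has also been proved for the cutoff Boltzmann equation with very hard potentials [2]. Those singularities are hydrodynamic implosions, and the kernels lie outside the physical range. To my knowledge, no finite-time blow-up from bounded data of finite mass was known for the Coulomb case $\gamma=-3$.

### New results

**Theorem 1 (blow-up).** *There is $f_0\in C^\infty(\mathbb R^3\times\mathbb R^3)$ with $0\le f_0\le1$, supported in $\{|v|\le1\}$, with finite mass, energy, entropy and Fisher information $\iint|\nabla_{x,v}f_0|^2/f_0$, such that the following holds. Equation (1) has a solution on $[0,1)$ with datum $f_0$. Every such solution satisfies*

$$
\|f(t)\|_{L^\infty(\mathbb R^6)}=\frac1{1-t}\qquad(0\le t<1),
$$

*while, for every $p\in[1,\infty)$,*

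$$
\sup_{t<1,\ x\in\mathbb R^3}\int\big(\langle v\rangle^2f+f|\log f|+f^p\big)\,dv<\infty. \tag{3}
$$

**Theorem 2 (optimality of (2)).** *Let $0<T<1$ and $M<1/(1-T)$. There is $f_0\in C_c^\infty(\mathbb R^6)$ with $0\le f_0\le1$, supported in an arbitrarily small ball, such that every solution on $[0,T]$ with datum $f_0$ satisfies $f(T,0,0)\ge M$. The same holds for $x\in\mathbb T^3$.*

Thus global existence fails in the class of [5, 9], and the failure is invisible in the mass, energy and entropy densities. The diffusion in (1) gives no improvement over the ODE $y'=y^2$. By the scaling (4) below, blow-up also occurs for data that are arbitrarily small in $L^\infty$.

The data in Theorem 2 can be taken with arbitrarily small Fisher information. So even on the torus, no bound on $\sup_{t<1}\|f(t)\|_\infty$ follows from upper bounds on the weighted $L^\infty$ norms, mass, energy, entropy and Fisher information of $f_0$.

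**What is not proved.** In Theorem 1 the large values occur at points $X_j\to\infty$. The derivatives of $f_0$ are not uniformly bounded, and its mass density is not bounded below. Whether one Schwartz datum, or one smooth periodic datum, can blow up remains open.

### The mechanism

Suppose $f\ge M$ near $(x,v)=(0,0)$ at time $\tau$. Send in a burst of particles of speed about $U\gg1$ and phase-space density about $1/U$, along lines that miss a tiny ball $\{|x|\le2\ell\}$. The burst is part of the initial datum, and it has almost no effect before it arrives. In a time of order $1/U$ it heats the gas outside the ball so strongly that $f$ becomes very small there. The gas inside is unaffected.

The surviving gas then expands. After a time $\theta$, its velocity distribution at the origin has a flat top of width $\ell/\theta$, and its diffusivity is of order $M\ell^2/\theta^2$. The flat top therefore survives for a time $\delta$ independent of $\ell$. During this time its height follows $y'=y^2$, up to an error $O(\delta^2)$. We then repeat with a much faster burst and a much smaller ball.

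The procedure is modelled on evaporative cooling. That Coulomb collisions do not weaken under free expansion is known from homoenergetic flows, and is central in Li's work near vacuum [12]. Our polynomial barriers are in the spirit of [5, 7, 9]. The only nonelementary result we quote is local existence from [9].

## 2. Comparison principles

All times lie in $[0,1]$. The letter $C$ denotes an absolute constant unless stated otherwise, and matrices carry the operator norm. We use $|A[g]|\le a[|g|]$ and $|A[g]:D^2\Phi|\le a[|g|]\,|D^2\Phi|$.

If $f$ is a solution, then so is

$$
\lambda f(\lambda t,\ X+\lambda\mu x,\ \mu v),\qquad \lambda,\mu>0,\quad X\in\mathbb R^3. \tag{4}
$$

Given a solution $f$, define the linear operator

$$
L=\mathcal T-A[f]:D^2-f.
$$

Its coefficients are bounded on compact time intervals, and $Lf=0$. A *supersolution* is a regular function $P\ge0$ with $LP\ge0$.

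**Lemma 3.** *Let $A\ge0$ and $c$ be bounded on $[t_1,t_2]\times\mathbb R^6$. Let $u$ be regular and bounded above, with $u(t_1)\le0$ and $(\mathcal T-A:D^2-c)u\le0$ on $\{u>0\}$. Then $u\le0$. The same holds in a compact region if also $u\le0$ on its lateral boundary.*

*Proof.* Let $Y=1+|x-tv|^2+|v|^2$. Choose $\Lambda>\sup c$ so that $(\mathcal T-A:D^2-c)(e^{\Lambda t}Y)>0$. If $u$ is positive somewhere, then for small $\varepsilon>0$ the function $e^{-\Lambda t}u-\varepsilon Y$ has a positive maximum off the initial and lateral boundaries. At that point $(\mathcal T-A:D^2-c)(u-\varepsilon e^{\Lambda t}Y)>0$, a contradiction. ∎

If $y'=y^2$, then $(\mathcal T-A[f]:D^2)(f-y)=(f+y)(f-y)$. Lemma 3 therefore gives

$$
\|f(s)\|_\infty^{-1}\le\|f(t)\|_\infty^{-1}+t-s\qquad(s\le t), \tag{5}
$$

which contains (2).

The next lemma lets us use a proposed upper bound for $f$ when estimating $A[f]$.

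**Lemma 4.** *Let $f$ be a solution and $P$ a supersolution on $[t_1,t_2]$. Let $\Phi\ge0$ be regular, with $\langle v\rangle^4|D^2\Phi|\le C_\Phi(1+\sqrt{\log\langle x\rangle})$. Suppose that*

$$
\mathcal T\Phi\ge\big(a[\min(f,\Phi)]+a[P]\big)|D^2\Phi|+(\Phi+P)\Phi\quad\text{on }\{f>\Phi+P\}.
$$

*If $f\le\Phi+P$ at time $t_1$, then $f\le\Phi+P$ on $[t_1,t_2]$.*

*Proof.* Let $u=f-\Phi-P$. Then $f\le\min(f,\Phi)+P+u_+$. On $\{u>0\}$ we have $\Phi<f$, so

$$
Lu\le-L\Phi\le a[u_+]|D^2\Phi|+\Phi u\le a[u_+]|D^2\Phi|+fu.
$$

Set $W=e^{\Lambda t}\langle v\rangle^{-4}\big(\langle x-tv\rangle\langle v\rangle\big)^{t/2}$. The inequality $\langle y+z\rangle\le\sqrt2\langle y\rangle\langle z\rangle$ gives

$$
\mathcal TW\ge\big(\Lambda-1+\tfrac12\log\langle x\rangle\big)W,\qquad
a[W]\le Ce^{\Lambda t}\langle x\rangle^{t/2}\le C\langle v\rangle^4W.
$$

Also $|D^2W|\le CW$. Hence $(L-f)W\ge2a[W]|D^2\Phi|$ for large $\Lambda$.

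The number $E=\sup u_+/W$ is finite, because $\langle v\rangle^4f$ is bounded. On $\{u>0\}$ we have $(L-f)(u-EW/2)\le0$. Lemma 3 gives $u\le EW/2$, so $E=0$. ∎

For $\alpha\ge0$, $\beta>0$ and $t_*\in[0,1]$, put

$$
q=1+\alpha|x-(t-t_*)v|^2+\beta|v|^2,\qquad \kappa(t)=\alpha(t-t_*)^2+\beta.
$$

Then $\mathcal Tq=0$. At fixed $(t,x)$ we can write $q=q_{\min}+\kappa|v-\bar v|^2$ with $q_{\min}\ge1$. For $m\in\{3,8\}$ and $N,B>0$, it follows that

$$
|D^2q^{-m/2}|\le C\kappa q^{-m/2-1},\qquad
a[\min(N,Bq^{-m/2})]\le\frac C\kappa N^{1-2/m}B^{2/m}. \tag{6}
$$

For the second bound, use $\min(N,Bq^{-m/2})\le N\min(1,\rho^m|v-\bar v|^{-m})$ with $\rho^2=(B/N)^{2/m}/\kappa$, and the boundedness of $a[\min(1,|v|^{-m})]$. In particular $a[q^{-m/2}]\le C/\kappa$.

**Lemma 5.** *Let $f\le N$ be a solution and $P$ a supersolution on $[t_1,t_2]$. Suppose $\kappa\,a[P]\le\lambda(t)q$ with $\lambda\ge0$ continuous. If $m\in\{3,8\}$ and $f\le B_1q^{-m/2}+P$ at time $t_1$, then*

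$$
f\le B(t)q^{-m/2}+P,\qquad B(t)=B_1\exp\Big(C\int_{t_1}^t(N+\lambda)\Big).
$$

*Proof.* Let $\Phi=B(t)q^{-m/2}$. On $\{f>\Phi+P\}$ we have $\Phi+P<N$, and hence $q^{-1}\le(N/B)^{2/m}$. By (6), on this set,

$$
a[\min(f,\Phi)]|D^2\Phi|\le CN\Phi,\qquad a[P]|D^2\Phi|\le C\lambda\Phi,\qquad(\Phi+P)\Phi\le N\Phi.
$$

Apply Lemma 4. ∎

For $\alpha=0$ and $P=0$, this is the propagation of decay found in [5, 7].

We use the following consequence of [9, Theorem 1.2].

> If $f_0\ge0$ is continuous and not identically zero, and $\langle v\rangle^8f_0$ is bounded, then (1) has a solution with datum $f_0$ and with $\langle v\rangle^8f$ bounded, on a time interval whose length depends only on an upper bound for $\|\langle v\rangle^8f_0\|_\infty$.

If also $f_0\le1$, then (2) and Lemma 5 bound $\langle v\rangle^8f$ on $[0,T]$ for every $T<1$. Restarting the local result gives a solution on $[0,1)$. We do not need uniqueness, since our estimates apply to every solution.

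## 3. The amplification step

Fix $N\ge1$. A *datum* is a function $F\in C_c^\infty(\mathbb R^6)$ with $0\le F\le1$. Each stage of the construction must tolerate the particles that will be added at later stages. The following definition provides for this.

**Definition.** A solution $f\le N$ on $[0,\tau]$ is an *$\eta$-realization* of $F$ if there are a supersolution $P$ and a continuous function $e\ge0$ such that

$$
F\le f(0)\le F+P(0),\qquad P\le\eta\langle x\rangle^2,\qquad a[P]\le e(t)\langle x\rangle^2,\qquad\int_0^\tau e\le\eta.
$$

A pair $(\tau,M)$ is *attainable* if there are a datum $F$ and $\eta,r\in(0,1]$ such that every $\eta$-realization of $F$ on $[0,\tau]$ satisfies

$$
f(\tau,x,v)\ge M\quad\text{for }|x|,|v|\le r.
$$

The pair $(0,1)$ is attainable: take $F=1$ near the origin.

**Proposition 6.** *There is an absolute constant $C_*$ with the following property. If $(\tau,M)$ is attainable, $0<M\le N$, $0<\delta\le1/N$ and $\tau+\delta\le1$, then*

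$$
(\tau+\delta,\ M+\delta M^2-C_*N^3\delta^2)
$$

*is attainable.*

*Proof.* Let $F,\eta,r$ correspond to $(\tau,M)$. Put

$$
Z=1+|x|^2+|v|^2,\qquad q_0=1+|x-(t-\tau)v|^2+|v|^2.
$$

Then $q_0(\tau)=Z$ and $Z/3\le q_0\le3Z$. By Lemma 5 there is $B_0\ge N$, depending only on $F$ and $N$, with the following property. If $f\le N$ is a solution, and $P$ is a supersolution with $f(0)\le F+P(0)$ and $a[P]\le e(t)\langle x\rangle^2$, then

$$
f\le B_0\exp\Big(C_0\int_0^te\Big)q_0^{-4}+P. \tag{7}
$$

Here $C_0$ is absolute. Set $B=B_0\exp(C_0)$ and $\beta=(N/B)^{2/3}$.

We choose parameters in the order $\ell,K,V,R,U$. Let $D=C_1N$, where $C_1$ is the absolute constant arising in (18) below. Fix $\ell$ with

$$
0<\ell\le\frac r2,\qquad\frac{4\pi D\ell}{r^2\sqrt\beta}\le\delta^2. \tag{8}
$$

### Step 1. The shape of the burst

Take $\zeta\in C_c^\infty((1,2))$ with $\zeta\ge0$ and $\int\zeta=1$. For $V\ge4$, take a smooth $\psi:[0,\infty)\to[0,1]$ that vanishes on $[0,2\ell]\cup[2V,\infty)$, equals $1$ on $[3\ell,V]$, and is nondecreasing on $[0,V]$. With $\omega=w/|w|$, define

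$$
\Psi(y,w)=K\zeta(|w|)\,\zeta(y\cdot\omega)\,\psi(|y\times\omega|),\qquad
H(s,x)=\frac1{8\pi}\int\frac{\Pi(w)}{|w|}\Psi(x-sw,w)\,dw.
$$

Then $\Psi\in C_c^\infty(\mathbb R^6)$, and $H$ is smooth and positive semidefinite. Moreover $H(s,x)=0$ if $|x|\le2\ell$ or if $|s|\ge|x|+2$. Integrating first in $s$ and then in $|w|$ gives

$$
\Sigma(x):=\int_{\mathbb R}H(s,x)\,ds=\frac K{8\pi}\int_{S^2}\Pi(\omega)\psi(|x\times\omega|)\,d\omega.
$$

Let $\sigma(x)=\frac K{8\pi}\int_{S^2}\psi(|x\times\omega|)\,d\omega\le K/2$. Clearly $\Sigma\le\sigma I$ everywhere.

We claim that $\Sigma\ge\sigma I/2$ for $|x|\le V$. By axial symmetry it suffices to test the direction $x$ and the directions perpendicular to it. Let $\vartheta$ be the angle between $\omega$ and $x$. In a perpendicular direction, the azimuthal average of $\Pi(\omega)$ is $1-\frac12\sin^2\vartheta\ge\frac12$. In the direction $x$ it is $\sin^2\vartheta$. Since $\psi(|x|\sin\vartheta)$ is a nondecreasing function of $\sin^2\vartheta$, Chebyshev's integral inequality bounds that eigenvalue below by $2\sigma/3$. This proves the claim.

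Also $\sigma\ge cK$ for $4\ell\le|x|\le V$, with $c>0$ absolute.

For $R\ge V+2$ and $s\in[-R,R]$, let

$$
G(s,x,v)=B\,\mathbb E\big[Z(x,v+Y)^{-4}\big],
$$

where $Y$ is a centered Gaussian vector with covariance $2\int_{-R}^sH(s',x)\,ds'$. Taking the Fourier transform in $v$ shows that $G$ is smooth and

$$
\partial_sG=H:D^2G,\qquad G(-R)=BZ^{-4}.
$$

If $|x|\le V$, $s=R$ and $\sigma>0$, the covariance lies between $\sigma I$ and $2\sigma I$. The density of $Y$ at $y$ is then at most $C\min(\sigma^{-3/2},|y|^{-3})$. Since $\int Z^{-4}dv=C\langle x\rangle^{-5}$, we get

$$
G(R)\le CB\langle x\rangle^{-5}\sigma^{-3/2},\qquad G(R)\le CB\langle v\rangle^{-3}.
$$

For the second bound, use $G\le B$ and split according to whether $|Y|\le|v|/2$. That bound is immediate if $\sigma=0$.

If $|x|\ge V$, the inequality $Z(x,v)\le2\langle Y\rangle^2Z(x,v+Y)$ gives

$$
G(R)\le CB(1+K)^4Z^{-4}\le CB(1+K)^4V^{-5}Z^{-3/2}.
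$$

Choose $K$ large, and then $V$ large. Since $\ell^3\langle x\rangle^{-3}\le\langle x/\ell\rangle^{-3}$, we obtain, for every $R\ge V+2$,

$$
G(R)\le CB\langle v\rangle^{-3}\ \text{ everywhere},\qquad
G(R)\le\langle x/\ell\rangle^{-3}\ \text{ for }|x|\ge4\ell. \tag{9}
$$

From now on $C'$ denotes a constant that may depend on everything fixed so far, but not on $R$, $U$ or the solution.

### Step 2. Adding the burst preserves the previous stage

Set

$$
t_0=\tau+\frac RU,\qquad t_1=\tau+\frac{2R}U,\qquad s=U(t-t_0),
$$

$$
b(t,x,v)=\frac1U\Psi\Big(x-(t-t_0)v,\ \frac vU\Big),\qquad F_1=F+b(0).
$$

Then $\mathcal Tb=0$. For large $U$ we have $t_1<\tau+\delta$ and $b\le1$, and the supports of $F$ and $b(0)$ are disjoint. So $F_1$ is a datum.

Let $f$ be any $U^{-3}$-realization of $F_1$ on $[0,\tau+\delta]$, with associated functions $P_1$ and $e_1$. All estimates below are uniform in $f$.

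Put

$$
q_U=1+|x-(t-t_0)v|^2+\frac{|v|^2}{U^2},\qquad \kappa_U=\frac{1+s^2}{U^2}\le2.
$$

We have $F_1\le C'q_U(0)^{-4}$, $\langle x\rangle^2\le2U^2q_U$ and $\int U^2e_1\le1/U$. Lemma 5 gives $f\le C'q_U^{-4}+P_1$. Consequently

$$
\kappa_Ua[f]\le C'(1+U^2e_1)q_U.
$$

By (6), for a suitable $C'$ the function

$$
h=\frac{C'}U\exp\Big(C'\int_0^t(1+U^2e_1)\Big)q_U^{-4}
$$

is a supersolution with $h\ge b$, and with $h\ge1/U$ on $\operatorname{supp}b$. With a larger $C'$, it satisfies

$$
h\le\frac{C'}U,\qquad a[h]\le\frac{C'}{U\kappa_U}=\frac{C'U}{1+s^2}. \tag{10}
$$

Let $P=P_1+h$ and $e=e_1+C'U/(1+s^2)$. Then $P$ is a supersolution, with

$$
f(0)\le F+P(0),\qquad P\le C'U^{-1}\langle x\rangle^2,\qquad a[P]\le e\langle x\rangle^2.
$$

Since $dt=ds/U$,

$$
\int_0^{\tau+\delta}e\le C',\qquad\int_0^\tau e+\int_{t_1}^{\tau+\delta}e\le U^{-3}+\frac{C'}R. \tag{11}
$$

Take $R$ large, and then $U$ large. Then $f$ is an $\eta$-realization of $F$ on $[0,\tau]$. Attainability and (7) give

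$$
f(\tau)\ge M\ \text{ for }|x|,|v|\le r,\qquad f(\tau)\le BZ^{-4}+P(\tau), \tag{12}
$$

$$
f\le C'Z^{-4}+P\quad\text{on }[0,\tau+\delta]. \tag{13}
$$

### Step 3. The burst travels almost freely

On $\operatorname{supp}b$ we have $U\le|v|\le2U$ and $|x|\le C'U$. Use (10), (13) and $a[\langle v\rangle^{-8}]\le C\langle v\rangle^{-1}$. On $\operatorname{supp}b$ they give

$$
f\le\frac{C'}U,\qquad\kappa_Ua[f]\le C'(U^{-1}+U^2e_1).
$$

Direct differentiation gives $|D^2b|\le C'\kappa_U/U\le C'\kappa_Uh$ on $\operatorname{supp}b$. Therefore $|Lb|\le\dot\varepsilon h$ everywhere, where

$$
\varepsilon(t)=C'\int_0^t(U^{-1}+U^2e_1)\le\frac{2C'}U.
$$

Since $L(\varepsilon h)\ge\dot\varepsilon h$, we have $L(b-\varepsilon h)\le0\le L(b+\varepsilon h)$.

Apply Lemma 3 to $b-\varepsilon h-f$. Apply (7) with the supersolution $P_1+b+\varepsilon h$, which is at most $2P$ for large $U$. We obtain

$$
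b-\varepsilon h\le f\le b+\varepsilon h+P_1+C'Z^{-4}.
$$

By (10), $\varepsilon a[h]\le C'$. Hence $|A[f]-A[b]|\le C'+e_1\langle x\rangle^2$.

A change of variables gives

$$
A[b]=\frac U{8\pi}\int\frac{\Pi(w-v/U)}{|w-v/U|}\Psi(x-sw,w)\,dw.
$$

Here $1\le|w|\le2$, so $|A[b]-UH(s,x)|\le C'|v|$ for $|v|\le U/2$. Thus

$$
|A[f]-UH(s,x)|\le C'\langle v\rangle+e_1(t)\langle x\rangle^2\qquad(|v|\le U/2). \tag{14}
$$

### Step 4. The effect of the burst

In this step $R$ is fixed, and $o(1)$ refers to $U\to\infty$.

Let $\varphi(s,x,v)$ be any smooth solution of $\partial_s\varphi=H:D^2\varphi$ on $[-R,R]\times\mathbb R^6$ that is independent of $U$. Regard it as a function of $t\in[\tau,t_1]$ through $s=U(t-t_0)$. By (14), the terms of order $U$ in $L\varphi$ cancel. So on each fixed ball $\{Z\le\rho\}$,

$$
|L\varphi|\le k(t):=C''(1+e_1(t)),\qquad\int_\tau^{t_1}k=o(1), \tag{15}
$$

with $C''$ independent of $U$ and $f$. Note that for any constant $c\ge0$,

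$$
L\Big[\exp(N(t-\tau))\Big(c+\int_\tau^tk\Big)\Big]\ge k.
$$

We use this function for comparison twice.

*Upper bound.* Let $u=f-P-G$. By (12) and (13), $u(\tau)\le0$ and $u\le C'Z^{-4}$. Lemma 3 in $\{Z\le\rho\}$, with $c=C'\rho^{-4}$, gives

$$
u(t_1)\le C'\exp(N)\rho^{-4}+o(1).
$$

This also holds outside the ball. Since $\rho$ is arbitrary, $\sup u(t_1)_+=o(1)$. Taking the geometric mean with $C'Z^{-4}$, we get $u(t_1)\le\ell^3Z^{-3/2}$ for large $U$.

Combine this with (9), and use $f\le N$ for $|x|\le4\ell$. Since $\beta=(N/B)^{2/3}$,

$$
(f-P)(t_1)\le C\min\big(N\langle x/\ell\rangle^{-3},\,B\langle v\rangle^{-3}\big)
\le CN\Big(1+\frac{|x|^2}{\ell^2}+\beta|v|^2\Big)^{-3/2}. \tag{16}
$$

The constant in (16) is absolute. This is what allows the step to be repeated.

*Lower bound.* Take a smooth $\chi(x,v)\in[0,1]$, supported in $\{|x|\le2\ell,\ |v|\le r\}$ and equal to $1$ on $\{|x|\le\ell,\ |v|\le r/2\}$. Since $H=0$ on its support, (15) applies to $\varphi=M\chi$. By (12), $M\chi\le f(\tau)$. Lemma 3, in a ball containing the support of $\chi$, gives $f(t_1)\ge M\chi-o(1)$. So for large $U$,

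$$
f(t_1,x,v)\ge M(1-\delta^2)\qquad(|x|\le\ell,\ |v|\le r/2). \tag{17}
$$

### Step 5. Expansion and growth

For $t\in[t_1,\tau+\delta]$, put

$$
\theta=t-t_1,\qquad\xi=\frac{x-\theta v}\ell,\qquad q_1=1+|\xi|^2+\beta|v|^2,\qquad\kappa_1=\frac{\theta^2}{\ell^2}+\beta.
$$

We have $\kappa_1a[P]\le C'e\,q_1$. By (11), $C'\int_{t_1}^{\tau+\delta}e\le1$ when $R$ and $U$ are large. Since $N\delta\le1$, Lemma 5 and (16) give $f\le CNq_1^{-3/2}+P$. Hence

$$
a[f]\le\frac D{\kappa_1}+e\langle x\rangle^2,\qquad D=C_1N, \tag{18}
$$

with $C_1$ absolute.

Work in the region $\mathcal O=\{t_1\le t\le\tau+\delta,\ |\xi|\le1,\ |v|\le r/2\}$, where $|x|\le1$. Define

$$
p=|\xi|^4+12D\theta|\xi|^2+12D^2\theta^2+\frac{4|v|^2}{r^2}+E(t),
\qquad
E(t)=\delta^2+\int_{t_1}^t\Big(\frac{8D}{r^2\kappa_1}+C'e\Big).
$$

Since $\mathcal T\xi=0$,

$$
\mathcal Tp=D(12|\xi|^2+24D\theta)+E',\qquad
|D^2p|\le\kappa_1(12|\xi|^2+24D\theta)+\frac8{r^2}.
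$$

Choose the constant $C'$ in $E$ to be at least twice the supremum over $\mathcal O$ of the last bound. Then (18) gives

$$
(\mathcal T-A[f]:D^2)p\ge0\quad\text{in }\mathcal O.
$$

Also $\int_0^\infty d\theta/\kappa_1=\pi\ell/(2\sqrt\beta)$. So (8) and (11) give $E\le3\delta^2$ when $R$ and $U$ are large.

On the lateral boundary of $\mathcal O$ we have $p\ge1$, and at time $t_1$ we have $p\ge\delta^2$. By (17) and Lemma 3, $f\ge M(1-p)$ in $\mathcal O$. It follows that

$$
f^2\ge2Mf-M^2\ge M^2(1-2p).
$$

Now let $\underline f=M(1-p)+M^2\theta(1-2p)$. Then

$$
(\mathcal T-A[f]:D^2)\underline f\le M^2(1-2p)\le f^2.
$$

Moreover $\underline f\le f$ on the initial and lateral boundaries. Lemma 3 gives $f\ge\underline f$ in $\mathcal O$.

At $t=\tau+\delta$ we have $\theta=\delta-2R/U$. There is a neighborhood of $(x,v)=(0,0)$, independent of $f$, on which $p\le(12C_1^2N^2+4)\delta^2$ at that time. Take $U$ so large that $2RN^2/U\le\delta^2$. Since $M+2M^2\theta\le3N$, on this neighborhood

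$$
f(\tau+\delta)\ge M+\delta M^2-\delta^2-3N(12C_1^2N^2+4)\delta^2\ge M+\delta M^2-C_*N^3\delta^2.
$$

This holds for every $U^{-3}$-realization of $F_1$, which proves the proposition. ∎

**Corollary 7.** *If $0<T<1$ and $M<1/(1-T)\le N$, then $(T,M)$ is attainable.*

*Proof.* Let $\delta=T/n$ and $y_k=1/(1-k\delta)$. Define $M_0=1$ and $M_{k+1}=M_k+\delta M_k^2-C_*N^3\delta^2$. For $k<n$,

$$
0\le y_{k+1}-y_k-\delta y_k^2\le N^3\delta^2.
$$

For large $n$, induction gives $1\le M_k\le y_k\le N$ and

$$
y_{k+1}-M_{k+1}\le(1+2N\delta)(y_k-M_k)+(C_*+1)N^3\delta^2.
$$

Thus $M_n\to1/(1-T)$ as $n\to\infty$. Each pair $(k\delta,M_k)$ is attainable by Proposition 6. ∎

## 4. Proof of Theorem 2

We first show that distant matter is an admissible perturbation.

**Lemma 8.** *Given $N,A_0,K_0,\eta>0$, there is $d$ with the following property. If $f$ is a solution on $[0,\tau]$ with $f\le N$, $a[f]\le A_0$, and*

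$$
F\le f(0)\le F+K_0\langle v\rangle^{-4}\mathbf 1_{\{|x|\ge d\}},
$$

*then $f$ is an $\eta$-realization of $F$.*

*Proof.* Let $P=K_0d^{-1}e^{\Lambda t}\langle x-tv\rangle\langle v\rangle^{-4}$. Since $|D^2P|\le CP$, this is a supersolution for $\Lambda=N+CA_0$. It satisfies $f(0)\le F+P(0)$ and $P+a[P]\le CK_0d^{-1}e^\Lambda\langle x\rangle$. Take $d$ large. ∎

To prove Theorem 2, let $N=1/(1-T)$, and let $F,\eta$ be given by Corollary 7. Put $f_0(x,v)=F(x/\mu,v/\mu)$ with $\mu$ small.

If $f$ is a solution with datum $f_0$, then $g(t,x,v)=f(t,\mu x,\mu v)$ is a solution with datum $F$. By (2), $g\le N$. So $g$ is an $\eta$-realization with $P=0$, and $f(T,0,0)=g(T,0,0)\ge M$.

On the torus, regard $f$ as a periodic function on $\mathbb R^6$. Then

$$
g(0,x,v)=\sum_{n\in\mathbb Z^3}F(x-n/\mu,v),
$$

and the supports are disjoint for small $\mu$. Lemma 5, with $\alpha=0$ and $P=0$, bounds $a[g]$ independently of $\mu$. By Lemma 8, $g$ is an $\eta$-realization of $F$ for small $\mu$. The same conclusion follows. ∎

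Since $F$ is nonnegative and belongs to $C_c^\infty$, the quotient $|\nabla F|^2/F$ is bounded. So the Fisher information of $f_0$ is $O(\mu^4)$.

## 5. Proof of Theorem 1

For $j\ge1$ put

$$
T_j=1-2^{-j},\qquad\lambda_j=1-2^{-j-1},\qquad N_j=2^{j+1}.
$$

By Corollary 7 with $N=N_j$, the pair $(T_j,2^{j-1})$ is attainable. Let $F_j$ and $\eta_j$ be a corresponding datum and tolerance. We take

$$
f_0(x,v)=\sum_{j\ge1}\lambda_jF_j\Big(\frac{\lambda_j(x-X_j)}{\mu_j},\frac v{\mu_j}\Big). \tag{19}
$$

We choose the $\mu_j$ first, and then the $X_j$.

### Step 1. A barrier for one summand, valid up to time 1

Fix $j$. Choose $\varepsilon\in(0,1/2)$ with $(1+2\varepsilon)\lambda_j<1$, and set

$$
y(t)=\frac1{1+2\varepsilon-(1+\varepsilon)t},\qquad
S=e^{-\Lambda t}\,\frac{|x-tv|^2+|v|^2}{\rho^2},\qquad
\phi=\frac y{1+S^4}.
$$

On $[0,1]$ we have $1/2\le y\le1/\varepsilon$. Since $y(0)>\lambda_j$, we can choose $\rho$ so that $\phi(0,x,v)\ge\lambda_jF_j(\lambda_jx,v)$.

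Let $k=e^{-\Lambda t}(1+t^2)/\rho^2$. Then $D^2S=2kI$ and $|\nabla_vS|^2\le4kS$. Therefore

$$
a[\phi]\le\frac{Cy}k,\qquad
|D^2\phi|\le\frac{CkS^3}{1+S^4}\phi,\qquad
\mathcal T\phi=\Big((1+\varepsilon)y+\frac{4\Lambda S^4}{1+S^4}\Big)\phi.
$$

Thus $a[\phi]|D^2\phi|\le CyS^3(1+S^4)^{-1}\phi$. By Young's inequality, $CyS^3\le\varepsilon y/2+4\Lambda S^4$ for large $\Lambda$. Also $\phi\le y$.

Set $\varepsilon_j=\varepsilon/4$ and $\Phi_j(t,x,v)=\phi\big(t,(x-X_j)/\mu_j,v/\mu_j\big)$. The rescaling preserves these inequalities, so

$$
\mathcal T\Phi_j\ge a[\Phi_j]|D^2\Phi_j|+\Phi_j^2+\varepsilon_j\Phi_j\quad\text{on }[0,1]. \tag{20}
$$

Moreover $\Phi_j\le C_j\langle v/\mu_j\rangle^{-8}$, with $C_j$ independent of $\mu_j$ and $X_j$. Choose $\mu_j\le1$ so small that the following hold:

- The $j$-th summand of (19) is supported in $\{|x-X_j|\le2^{-j},\ |v|\le2^{-j}\}$, and its Fisher information is at most $2^{-j}$.
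- For all $t\in[0,1]$, all $x$, and $1\le p\le j$,

$$
\|a[\Phi_j]\|_{L^\infty_v}+\int\langle v\rangle^2\Phi_j\,dv+\|\Phi_j\|_{L^p_v}\le2^{-j}. \tag{21}
$$

### Step 2. Summing the barriers

With constants depending on $j$ but not on $X_j$, the function $\Phi_j$ is comparable to $Z_j^{-4}$, where $Z_j=1+|x-X_j|^2+|v|^2$. In the same sense, $|\mathcal T\Phi_j|+|\nabla_v\Phi_j|\lesssim\Phi_j$ and $|D^2\Phi_j|\lesssim\Phi_j/Z_j$. Hence there is $\Gamma_j\ge1$, independent of $X_j$, such that

$$
\Phi_j+|\mathcal T\Phi_j|+|\nabla_v\Phi_j|+a[\Phi_j]+\frac{|D^2\Phi_j|}{\Phi_j}+\langle v\rangle^4|D^2\Phi_j|\le\frac{\Gamma_j}{\langle x-X_j\rangle}. \tag{22}
$$

Let $d_j$ be given by Lemma 8 with parameters $N_j$, $A_0=2\mu_j^{-2}$, $K_0=2\langle1/\mu_j\rangle^4$ and $\eta_j$. Choose the points $X_j$ successively so that

$$
|X_j|\ge2^{j+1}\Gamma_j,\qquad\sqrt{\log(|X_j|/2)}\ge2^j\Gamma_j, \tag{23}
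$$

and, for $i\ne j$,

$$
|X_i-X_j|\ge2+2d_i+2d_j,\qquad
\frac{4\Gamma_i\Gamma_j}{|X_i-X_j|}\le2^{-i-j}\min(\varepsilon_i,\varepsilon_j). \tag{24}
$$

The supports in (19) are disjoint and locally finite, and their union has finite measure. So $f_0$ has all the properties listed in Theorem 1. By Section 2, a solution exists on $[0,1)$. Let $f$ be any such solution.

Put $\Phi=\sum_j\Phi_j$. By (23), the right side of (22) is at most $2^{-j}(1+\sqrt{\log\langle x\rangle})$; to see this, consider separately $|x|\le|X_j|/2$ and $|x|\ge|X_j|/2$. So $\Phi$ is regular and satisfies the growth hypothesis of Lemma 4.

For $i\ne j$, every $x$ is at distance at least $|X_i-X_j|/2$ from one of $X_i$ and $X_j$. By (22),

$$
a[\Phi_i]|D^2\Phi_j|+\Phi_i\Phi_j\le\frac{4\Gamma_i\Gamma_j}{|X_i-X_j|}(\Phi_i+\Phi_j).
$$

By (24), the sum of these terms over ordered pairs $i\ne j$ is at most $\sum_j\varepsilon_j\Phi_j$. Summing (20) therefore gives

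$$
\mathcal T\Phi\ge a[\Phi]|D^2\Phi|+\Phi^2.
$$

Since $f_0\le\Phi(0)$, Lemma 4 with $P=0$ gives $f\le\Phi$ on $[0,T]$ for every $T<1$.

Now (21) yields $a[f]\le1$, together with the moment and $L^p$ bounds in (3). For a fixed $p$, each of the finitely many $\Phi_j$ with $j<p$ is bounded in $L^p_v$ uniformly in $t$ and $x$. The entropy bound follows from

$$
f|\log f|\le f^2+|v|^2f+e^{-|v|^2/2}.
$$

This proves (3).

### Step 3. Blow-up

For $t\in[0,T_j]$, let

$$
f_j(t,x,v)=\lambda_j^{-1}f\Big(\frac t{\lambda_j},\ X_j+\frac{\mu_jx}{\lambda_j},\ \mu_jv\Big).
$$

By (4) this is a solution. By (2), $f_j\le1/(\lambda_j-T_j)=N_j$. Since $a[f]\le1$, we have $a[f_j]\le2\mu_j^{-2}$.

The function $f_j(0)-F_j$ comes from the other summands of (19). It lies between $0$ and $2$, and by (24) it is supported in $\{|x|\ge d_j,\ |v|\le1/\mu_j\}$. By Lemma 8, $f_j$ is an $\eta_j$-realization of $F_j$. With $t_j=T_j/\lambda_j$, we conclude that

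$$
f(t_j,X_j,0)\ge\lambda_j2^{j-1}\to\infty,\qquad t_j\to1.
$$

Finally, fix $t<1$. For large $j$, (5) gives

$$
\|f(t)\|_\infty^{-1}\le\|f(t_j)\|_\infty^{-1}+t_j-t.
$$

Letting $j\to\infty$ gives $\|f(t)\|_\infty\ge1/(1-t)$. The reverse inequality is (2). ∎
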